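\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}

\title{Beauville--Voisin relations and one-cycles over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beauville and Voisin showed that a divisor $z$ on a $K3$ surface satisfies
$\Delta_*z=z\times o+o\times z$ modulo rational equivalence. We prove that over
$\overline{\F}_p$, with rational coefficients, this relation holds for every
one-cycle on every smooth projective variety with trivial Albanese variety. More
generally, for arbitrary smooth projective $X$ and $Y$, a one-cycle on $X\times Y$
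is determined by its images in $X\times\Alb(Y)$ and $\Alb(X)\times Y$. This gives
cases of Beilinson's conjecture with no assumption on the motive: rational and
numerical equivalence agree for one-cycles on all products of regular surfaces, and
on the smooth hypersurfaces $f(x)=g(y)$ of any degree prime to $p$, where $f$ and
$g$ each have at least three variables. We also lift the Lefschetz
$\mathfrak{sl}_2$-triple of any surface over $\overline{\F}_p$ to rational
equivalence, and show that the vanishing of the modified small diagonal of a
regular surface can be tested at the generic point.
\end{abstract}

\section{Introduction}

Throughout the paper, varieties are smooth, projective and connected over an
algebraically closed field, and Chow groups have rational coefficients. A variety
$X$ is called \emph{regular} if its Albanese variety $\Alb(X)$ is a point. We write
$\Delta:X\to X\times X$ for the diagonal embedding. Given a point $o\in X$, the
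modified small diagonal of Gross and Schoen \cite{GS} is the cycle
\begin{equation}\label{eqgamma}
\Gamma^3(X,o)=\sum_{\emptyset\neq J\subset\{1,2,3\}}(-1)^{3-|J|}\Delta_J\in\CH(X^3),
\end{equation}
where $\Delta_J\cong X$ is the set of triples whose coordinates indexed by $J$ are
equal and whose other coordinates are $o$. Our starting point is the following
result.

\begin{theo}[Beauville--Voisin \cite{BV}]\label{theoBV}
Let $S$ be a complex projective $K3$ surface, and let $o$ be a point lying on a
rational curve of $S$. Then
\begin{align}
\Delta_*z&=z\times o+o\times z\quad\text{in }\CH_1(S^2),
\text{ for every } z\in\CH_1(S),\label{eqBV1}\\
\Gamma^3(S,o)&=0\quad\text{in }\CH_2(S^3).\label{eqBV2}
\end{align}
\end{theo}

O'Grady \cite{OG} conjectured an analogue of (\ref{eqBV2}) for all hyper-K\"ahler
varieties, and Voisin \cite{Vo} derived it from the Beauville--Voisin relations in
the case of Hilbert schemes of $K3$ surfaces. In cohomology, (\ref{eqBV1}) and
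(\ref{eqBV2}) are true on any regular surface. In the Chow ring, their known proofs
use special geometry, such as rational or constant cycle curves; see
\cite[Lemma 3.1 and Theorem 3.2]{Xu} for a recent instance. Over $\mathbb{C}$ some
hypothesis of this kind is unavoidable (Remark \ref{remacomplex}).

Over $k=\overline{\F}_p$ the expectation is different. Any two points of a variety
$X$ lie on a connected curve, and the $k$-points of a Jacobian are torsion. Hence
all points of $X$ have the same class $o_X$, or simply $o$, and $\CH_0(X)=\Q\,o$.
Beilinson's conjecture predicts that rational and numerical equivalence agree for
cycles of every dimension, so (\ref{eqBV1}) and (\ref{eqBV2}) should hold on every
regular surface over $k$. The conjecture is elementary for divisors and
zero-cycles. Soul\'e \cite{So} proved it for one-cycles on products of curves,
abelian varieties and related varieties. Kahn \cite{Ka} proved it for all cycles
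on a variety whose motive is of abelian type and which satisfies the Tate
conjecture. We refer to \cite{BS} for a recent discussion. These arguments need a
polynomial equation for the Frobenius endomorphism of the motive of $X$. No such
equation is known for an arbitrary surface of general type.

From now on, the base field is $k=\overline{\F}_p$. Our first result is that
(\ref{eqBV1}) holds there with no geometric hypothesis, and in every dimension.

\begin{theo}\label{theodiag}
Let $X$ be a regular variety over $\overline{\F}_p$. Then for every
$z\in\CH_1(X)$,
$$\Delta_*z=z\times o+o\times z\quad\text{in }\CH_1(X\times X).$$
\end{theo}

This is a special case of the following K\"unneth theorem, which is the main
result of the paper.

\begin{theo}\label{theomain}
Let $X$ and $Y$ be arbitrary varieties over $\overline{\F}_p$. Then the map
$$\CH_1(X\times Y)\longrightarrow
\CH_1(X\times\Alb(Y))\oplus\CH_1(\Alb(X)\times Y)$$
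induced by the Albanese morphisms is injective. In particular, if $X$ and $Y$ are
regular, then
\begin{equation}\label{eqkunneth}
\CH_1(X\times Y)=\bigl(\CH_1(X)\times o_Y\bigr)\oplus
\bigl(o_X\times\CH_1(Y)\bigr).
\end{equation}
\end{theo}

We obtain two families of cases of Beilinson's conjecture. To our knowledge, they
were previously available only under additional assumptions on the motives
involved.

\begin{coro}\label{coroprod}
Let $S_1,\ldots,S_r$ be regular surfaces over $\overline{\F}_p$. Then
$$\CH_1(S_1\times\cdots\times S_r)\cong\bigoplus_i{\rm NS}(S_i)_\Q,$$
and rational and numerical equivalence agree on this group. They also agree for
one-cycles on the Hilbert scheme $S^{[n]}$, for every regular surface $S$ and
every $n$.
\end{coro}

\begin{coro}\label{corohyp}
Let $a,b\geq2$, and let $W\subset\PP^{a+b+1}$ be a smooth hypersurface over
$\overline{\F}_p$, of degree $d$ prime to $p$, with an equation of the form
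$$f(x_0,\ldots,x_a)=g(y_0,\ldots,y_b).$$
Then $\CH_1(W)$ is one-dimensional, generated by the class of a line.
\end{coro}

Corollary \ref{corohyp} is an instance of the conjectural weak Lefschetz theorem
for Chow groups, which goes back to Hartshorne \cite{Ha}. The results obtained by
means of linear subspaces, such as those of \cite{ELV}, require the degree to be
small compared with the dimension. Here the degree is unbounded, already for
fourfolds.

We next return to surfaces. For abelian varieties, K\"unnemann \cite{Ku} lifted the
Lefschetz $\mathfrak{sl}_2$-action on cohomology to rational equivalence. For a
surface, Murre \cite{Mu} constructed a Chow--K\"unneth decomposition and the
Lefschetz isomorphisms between its outer pieces. What remains to be controlled is
the action of the polarization on the middle piece.

\begin{theo}\label{theosl2}
Let $S$ be any surface over $\overline{\F}_p$, let $H$ be an ample divisor and let
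$L=\Delta_*H$. There are a Chow--K\"unneth decomposition
$\Delta_S=\pi^0+\cdots+\pi^4$ and a correspondence $\Lambda\in\CH^1(S\times S)$
such that, with $\theta=\sum_i(i-2)\pi^i$,
$$[L,\Lambda]=\theta,\qquad[\theta,L]=2L,\qquad[\theta,\Lambda]=-2\Lambda
\quad\text{in }\CH(S\times S).$$
\end{theo}

Our last result reduces the second Beauville--Voisin relation to a statement on a
single zero-cycle.

\begin{theo}\label{theogamma}
Let $S$ be a regular surface over $k=\overline{\F}_p$, let $K=k(S)$ and let
$\eta\in S(K)$ be the generic point. Then $\Gamma^3(S,o)=0$ if and only if
$(\eta-o)\times(\eta-o)=0$ in $\CH_0((S\times S)_K)$.
\end{theo}

All these statements are unconditional. They fall short of the questions that
motivate them: we prove neither O'Grady's conjecture nor the relation
(\ref{eqBV2}) for every regular surface over $\overline{\F}_p$. Remark
\ref{remalimit} explains where the method stops.

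\begin{rema}\label{remacomplex}{\rm
Theorems \ref{theodiag} and \ref{theomain} are false over $\mathbb{C}$. By
Mumford's theorem \cite{Mum}, a complex $K3$ surface contains two points $x_1,x_2$
with different classes in $\CH_0$. Blow them up, and let $E_1,E_2$ be the
exceptional curves. Applying both sides of (\ref{eqBV1}) for $z=E_i$ to the divisor
$E_i$ gives $x_i=o$. This cannot hold for both $i=1$ and $i=2$.}
\end{rema}

The proof of Theorem \ref{theomain} goes as follows. We write a one-cycle on
$X\times Y$ as a difference of two curves, each of which moves in a Lefschetz
pencil $(C_t)$ on an auxiliary surface. Up to an explicit correction term, the
class of $C_t$ is annihilated by a polynomial in the Frobenius of $Y$, namely the
characteristic polynomial of the variable part of the Jacobian of $C_t$. The class
does not depend on $t$, while these polynomials have no common root. The use of
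Frobenius on Chow groups is due to Soul\'e \cite{So}. The absence of a common root
is a form of Deligne's gcd theorem \cite[4.5]{D2}, which Katz and Messing \cite{KM}
used to compare cohomology theories. Our contribution is to apply it to a rational
equivalence class, through the Frobenius of a single factor.

Section \ref{sectau} defines the correction term. Theorems \ref{theodiag} and
\ref{theomain} are proved in Section \ref{secmain}, and the two corollaries in
Section \ref{seccoro}. Section \ref{secsurf} contains the proofs of Theorems
\ref{theosl2} and \ref{theogamma}.

\section{Cycles $\tau(z)$}\label{sectau}

An element $\gamma\in\CH(U\times V)$ is viewed as a correspondence from $U$ to $V$,
and ${}^t\gamma$ denotes its transpose. The graph of a morphism $f$ is denoted by
$[f]$, so that $(f\times g)_*\gamma=[g]\circ\gamma\circ{}^t[f]$.

For a curve $C$ with Jacobian $J(C)$, put
$$\pi_C=\Delta_C-C\times o-o\times C\in\CH^1(C\times C).$$
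This is a symmetric idempotent. Since $\CH_0(C)=\Q\,o$, it acts as zero on
$\CH(C)$. We will use Weil's description of correspondences between two curves
(see \cite[Section 3]{Sc}), which over $k$ reads
\begin{equation}\label{eqweil}
\CH^1(C\times C')=\Q\,(C\times o)\oplus\Q\,(o\times C')\oplus
{\rm Hom}(J(C),J(C'))_\Q .
\end{equation}
The last summand consists of the $\gamma$ such that $\gamma\circ\pi_C=\gamma$. On
it, composition of correspondences is composition of homomorphisms, and
transposition is adjunction with respect to the principal polarizations. By the
positivity of the Rosati involution, for $\gamma\in{\rm Hom}(J(C),J(C'))_\Q$,
\begin{equation}\label{eqpos}
{}^t\gamma\circ\gamma=0\ \Longrightarrow\ \gamma=0 .
\end{equation}
In particular, if $Q\in{\rm End}(J(C))_\Q$ is symmetric, the algebra $\Q[Q]$ is
reduced, hence is a product of fields. We let $Q^+\in\Q[Q]$ be the element obtained
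by inverting the nonzero components of $Q$. It is symmetric and satisfies
$$QQ^+Q=Q,\qquad Q^+QQ^+=Q^+,\qquad (nQ)^+=n^{-1}Q^+\quad(n\geq1).$$

Now fix two varieties $X$ and $Y$, together with Albanese morphisms, and let
$A=\Alb(X)\times\Alb(Y)$. Choose a curve $T$ and a morphism
$T\to\widehat A={\rm Pic}^0(A)$ which induces a surjection $J(T)\to\widehat A$. If
$A=0$, take $T=\PP^1$. Let $\D\in\CH^1(T\times A)$ be the pull-back of the
Poincar\'e class, composed with $\pi_T$ so that $\D\circ\pi_T=\D$. For a variety
$V$ mapping to $A$, we write $\D_V$ for the pull-back of $\D$ to $T\times V$.

For $z\in\CH_1(X\times Y)$, define
\begin{align*}
e_X(z)&=pr_{T\times X\,*}\bigl(\D_{X\times Y}\cdot(T\times z)\bigr)
\in\CH_1(T\times X),\\
e_Y(z)&=pr_{T\times Y\,*}\bigl(\D_{X\times Y}\cdot(T\times z)\bigr)
\in\CH_1(T\times Y),\\
Q(z)&=pr_{T\times T\,*}\bigl(\D_1\cdot\D_2\cdot(T\times T\times z)\bigr)
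\in\CH^1(T\times T),
\end{align*}
where $\D_1,\D_2$ are the two pull-backs of $\D_{X\times Y}$ to
$T\times T\times X\times Y$. These cycles are linear in $z$. If $z=(f,g)_*C$ for a
morphism $(f,g):C\to X\times Y$ from a curve, the projection formula gives
\begin{equation}\label{eqcurve}
e_X(z)=[f]\circ\D_C,\qquad e_Y(z)=[g]\circ\D_C,\qquad
Q(z)={}^t\D_C\circ\D_C .
\end{equation}
As $\D_C\circ\pi_T=\D_C$, we have $\D_C\in{\rm Hom}(J(T),J(C))_\Q$. By linearity,
$Q(z)$ is a symmetric element of ${\rm End}(J(T))_\Q$ for every $z$. We can
therefore define $\tau(z)\in\CH_1(X\times Y)$ by
\begin{equation}\label{eqtau}
\tau(z)=(pr_{X*}z)\times o_Y+o_X\times(pr_{Y*}z)
+e_Y(z)\circ Q(z)^+\circ{}^te_X(z).
\end{equation}
The last term is zero when $X$ and $Y$ are regular. In general $\tau$ is not
additive, but it satisfies $\tau(nz)=n\tau(z)$ for $n\geq1$.

\begin{lemm}\label{lemdepend}
The cycle $\tau(z)$ depends only on the images of $z$ in $\CH_1(X\times\Alb(Y))$
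and $\CH_1(\Alb(X)\times Y)$.
\end{lemm}

\begin{proof}
The divisor $\D_{X\times Y}$ is pulled back from $T\times X\times\Alb(Y)$. By the
projection formula, $pr_{X*}z$, $e_X(z)$ and $Q(z)$ are determined by the first
image. In the same way, $pr_{Y*}z$ and $e_Y(z)$ are determined by the second.
\end{proof}

\begin{lemm}\label{lemvan}
Let $(f,g):C\to X\times Y$ be a morphism from a curve and let $z=(f,g)_*C$. Let
$N\subset J(C)$ be the largest abelian subvariety contained in the kernel of
$J(C)\to A$. Then
$$z-\tau(z)=[g]\circ\nu\circ{}^t[f]$$
for some $\nu\in{\rm Hom}(J(C),N)_\Q\subset{\rm End}(J(C))_\Q$.
\end{lemm}

\begin{proof}
Write $\rho=\D_C$ and $Q={}^t\rho\circ\rho$, and set
$$\nu=\pi_C-\rho\circ Q^+\circ{}^t\rho\in{\rm End}(J(C))_\Q .$$
Then $\Delta_C=C\times o+o\times C+\rho\circ Q^+\circ{}^t\rho+\nu$. We push this
equality forward by $f\times g$. The left hand side gives $z$, and by
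(\ref{eqcurve}) the first three terms on the right give $\tau(z)$. This proves the
formula.

It remains to show that $\nu$ takes its values in $N$. Let $\epsilon=\pi_T-Q^+Q$.
Then ${}^t(\rho\epsilon)\circ(\rho\epsilon)=\epsilon Q\epsilon=0$, so
$\rho\epsilon=0$ by (\ref{eqpos}). Transposing, we find
$${}^t\rho\circ\nu=\epsilon\circ{}^t\rho=0.$$
Up to sign, $\rho$ is the composite $J(T)\to\widehat A\to J(C)$, and thus
${}^t\rho$ is the composite $J(C)\to A\to J(T)$. The map $A\to J(T)$ is dual to a
surjection, so its kernel is finite. Hence the composite of $\nu$ with $J(C)\to A$
vanishes, as required.
\end{proof}

\section{Proof of Theorem \ref{theomain}}\label{secmain}

Fix a prime $\ell\neq p$, and write $H^1(\,\cdot\,)$ for \'etale cohomology with
coefficients in $\Q_\ell$. The main step is the following proposition.

\begin{prop}\label{propkey}
Let $S$ be a surface and let $(f,g):S\to X\times Y$ be a morphism such that
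$H^1(X\times Y)\to H^1(S)$ is surjective. Let $H$ be an ample divisor on $S$ and
let $z=(f,g)_*H$. Then $z=\tau(z)$ in $\CH_1(X\times Y)$.
\end{prop}

Since $\tau(nz)=n\tau(z)$, we may replace $H$ by a multiple. We can thus assume
that $H$ is very ample and that $|H|$ contains a Lefschetz pencil
$(C_t)_{t\in\PP^1}$ \cite[Expos\'e XVII]{SGA7}. Choose a finite field $\F_q$ over
which $X$, $Y$, $S$, $f$, $g$, the Albanese morphisms and the pencil are defined.
Let $U\subset\PP^1_{\F_q}$ be the open set parametrizing the smooth members.

The vanishing cohomology groups $E_t\subset H^1(C_t)$ form a lisse sheaf on $U$.
We use two results of Deligne:
\begin{itemize}
\item $H^1(C_t)$ is the orthogonal direct sum of $H^1(S)$ and $E_t$
\cite[4.3.9]{D2};
\item the image of the geometric fundamental group of $U$ is open in the
symplectic group ${\rm Sp}(E_t)$ (the Kazhdan--Margulis theorem,
\cite[5.10]{D1}).
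\end{itemize}
For $t\in U(k)$, let $r(t)$ be the degree of $t$ over $\F_q$. Let $F_t$ be the
Frobenius endomorphism of $C_t$ relative to $\F_{q^{r(t)}}$, and let $P_t$ be the
characteristic polynomial of $F_t^*$ on $E_t$. The next lemma is the case of the
gcd theorem that we need; we recall its proof.

\begin{lemm}\label{lemgcd}
For every $\alpha\in\overline{\Q}_\ell$, there is a point $t\in U(k)$ such that
$P_t(\alpha^{r(t)})\neq0$.
\end{lemm}

\begin{proof}
If the vanishing cohomology is zero, then $P_t=1$. So assume that it is nonzero,
and that $P_t(\alpha^{r(t)})=0$ for all $t$. Let $E$ be the corresponding
representation of the arithmetic fundamental group $\pi_1(U)$. This group is
compact, so the eigenvalues of its elements are $\ell$-adic units, and $\alpha$ is
a unit. Let $\deg:\pi_1(U)\to\widehat{\mathbb{Z}}$ be normalized so that the
geometric Frobenius at $t$ has degree $r(t)$. The function
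$$\sigma\longmapsto\det\bigl(\alpha^{\deg\sigma}-\sigma\mid E\bigr)$$
on $\pi_1(U)$ is continuous and vanishes at all geometric Frobenius elements. By
the Chebotarev theorem it is identically zero. Thus $\det(1-\sigma)=0$ on the
geometric monodromy group, which is Zariski dense in ${\rm Sp}(E)$. This is absurd,
because $-1\in{\rm Sp}(E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Put $\Phi=z-\tau(z)$. Let $F_Y$ be the Frobenius endomorphism of $Y$ relative to
$\F_q$, and consider the operator
$$\varphi=({\rm id}_X\times F_Y)_*:\CH_1(X\times Y)\to\CH_1(X\times Y),
\qquad\varphi(\gamma)=[F_Y]\circ\gamma .$$

Let $t\in U(k)$, and let $f_t,g_t$ be the restrictions of $f,g$ to $C_t$. As $C_t$
is linearly equivalent to $H$, we have $z=(f_t,g_t)_*C_t$. Lemma \ref{lemvan} then
gives
\begin{equation}\label{eqPhi}
\Phi=[g_t]\circ\nu_t\circ{}^t[f_t],\qquad
\nu_t\in{\rm Hom}(J(C_t),N_t)_\Q,
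\end{equation}
where $N_t$ is the largest abelian subvariety in the kernel of $J(C_t)\to A$. Note
that the left hand side of (\ref{eqPhi}) is independent of $t$.

The abelian variety $N_t$ is defined over $\F_{q^{r(t)}}$. By our hypothesis, the
image of $H^1(A)=H^1(X\times Y)$ in $H^1(C_t)$ is $H^1(S)$. Therefore
$$H^1(N_t)=H^1(C_t)/H^1(S)\cong E_t .$$
So $P_t$ is the characteristic polynomial of the Frobenius endomorphism of $N_t$.
In particular it has integer coefficients and annihilates this endomorphism. Under
(\ref{eqweil}), composition with $[F_t]$ becomes composition with the Frobenius
endomorphism of $J(C_t)$. It follows that
$$P_t([F_t])\circ\nu_t=0\quad\text{in }\CH^1(C_t\times C_t).$$
Since $g_t$ is defined over $\F_{q^{r(t)}}$, we also have
$F_Y^{r(t)}\circ g_t=g_t\circ F_t$. Combining this with (\ref{eqPhi}), we get, for
every $t\in U(k)$,
\begin{equation}\label{eqkill}
P_t(\varphi^{r(t)})\,\Phi=[g_t]\circ P_t([F_t])\circ\nu_t\circ{}^t[f_t]=0 .
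\end{equation}

By (\ref{eqkill}), the ideal of polynomials $R$ with rational coefficients such
that $R(\varphi)\Phi=0$ is nonzero. Let $\mu$ be its monic generator. Again by
(\ref{eqkill}), a root $\alpha\in\overline{\Q}_\ell$ of $\mu$ would satisfy
$P_t(\alpha^{r(t)})=0$ for all $t$, which Lemma \ref{lemgcd} excludes. Hence
$\mu=1$ and $\Phi=0$.
\end{proof}

To apply the proposition to an arbitrary one-cycle, we place the cycle on a
suitable surface.

\begin{lemm}\label{lemsurf}
Let $z$ be a one-cycle with integer coefficients on a variety $V$. There are a
surface $S$, a morphism $j:S\to V$ inducing an isomorphism on $H^1$, and a divisor
$Z$ on $S$ such that $j_*Z=z$.
\end{lemm}

\begin{proof}
Let $C$ be the disjoint union of the normalizations of the components of $z$. An
embedding of $C$ in $\PP^3$ makes $C$ a smooth closed subscheme of $V\times\PP^3$.
By \cite{KA}, a smooth closed subscheme of dimension one in a variety of dimension
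at least three is contained in a smooth hypersurface section of large degree.
Repeating this, we obtain a smooth surface $S\subset V\times\PP^3$ containing $C$.
By the weak Lefschetz theorem, $S$ is connected and
$H^1(V)=H^1(V\times\PP^3)\cong H^1(S)$. We take for $j$ the first projection, and
for $Z$ the combination of the components of $C$ with the multiplicities of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}]
Let $z\in\CH_1(X\times Y)$ have zero image in $\CH_1(X\times\Alb(Y))$ and in
$\CH_1(\Alb(X)\times Y)$. After multiplying $z$ by a positive integer, we can apply
Lemma \ref{lemsurf} and write $z=j_*Z$, with $j:S\to X\times Y$. Choose an ample
divisor $H$ on $S$ such that $H+Z$ is also ample, and put
$$z_1=j_*H,\qquad z_2=j_*(H+Z)=z_1+z .$$
Proposition \ref{propkey} gives $z_1=\tau(z_1)$ and $z_2=\tau(z_2)$. Lemma
\ref{lemdepend} gives $\tau(z_1)=\tau(z_2)$. Hence $z=z_2-z_1=0$.

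If $X$ and $Y$ are regular, this says that a one-cycle on $X\times Y$ is determined
by its two projections. Any $z$ has the same projections as
$(pr_{X*}z)\times o_Y+o_X\times(pr_{Y*}z)$, and (\ref{eqkunneth}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theodiag}]
Both projections of $\Delta_*z$ are equal to $z$. We conclude by
(\ref{eqkunneth}) with $Y=X$.
\end{proof}

\begin{rema}\label{remalimit}{\rm
The proof needs a polynomial equation for Frobenius only on the moving curves
$C_t$, where it comes from the Jacobian. For a two-cycle such as $\Gamma^3(S,o)$,
one would need such equations on moving surfaces, and these are not known. The
proof also says nothing about the part of a cycle carried by the fixed part of the
Jacobians $J(C_t)$. For this reason Theorem \ref{theomain} gives no information on
the product of a surface and a curve.}
\end{rema}

\section{Proof of Corollaries \ref{coroprod} and \ref{corohyp}}\label{seccoro}

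\begin{proof}[Proof of Corollary \ref{coroprod}]
A product of regular varieties is regular. By (\ref{eqkunneth}) and induction on
$r$, the projections induce an isomorphism
$$\CH_1(S_1\times\cdots\times S_r)\cong\bigoplus_i\CH_1(S_i).$$
Over $k$, a numerically trivial divisor class is torsion. So
$\CH_1(S_i)={\rm NS}(S_i)_\Q$, and the intersection form on this space is
nondegenerate. A numerically trivial one-cycle on the product has numerically
trivial projections, hence is zero.

By de Cataldo and Migliorini \cite{dCM}, the Chow motive of $S^{[n]}$ is a direct
summand of a finite sum of motives of varieties $S^j\times\PP^{i}$. So there are
correspondences which embed $\CH_1(S^{[n]})$ in a sum of groups
$\CH_1(S^j\times\PP^i)$. Correspondences preserve numerical triviality. By the
first part and the projective bundle formula, these groups contain no nonzero
numerically trivial class.
\end{proof}

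\begin{proof}[Proof of Corollary \ref{corohyp}]
We use the construction of Shioda and Katsura \cite{SK}. Since $W$ is smooth and
$p\nmid d$, the hypersurfaces $\{f=0\}\subset\PP^a$ and $\{g=0\}\subset\PP^b$ are
smooth, and so are
$$X=\{f(x)=u^d\}\subset\PP^{a+1},\qquad Y=\{g(y)=v^d\}\subset\PP^{b+1}.$$
As $a,b\geq2$, the varieties $X$ and $Y$ are regular, and
$$B=\{u=v=0\}=\{f=0\}\times\{g=0\}\subset X\times Y$$
is smooth and connected of codimension two. The formula
$$\bigl((x:u),(y:v)\bigr)\longmapsto(vx:uy)$$
defines a dominant rational map from $X\times Y$ to $W$. The coordinates $x_i$ have
no common zero on $X$, and the $y_j$ have none on $Y$. So the base scheme of this
map is $B$, and we get a surjective morphism $\psi:V\to W$ from the blow-up $V$ of
$X\times Y$ along $B$. In particular $\psi_*:\CH_1(V)\to\CH_1(W)$ is surjective.

Let $l\subset V$ be a fiber of the exceptional divisor over $B$. As
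$\CH_0(B)=\Q$, the blow-up formula shows that $l$ spans the kernel of
$\CH_1(V)\to\CH_1(X\times Y)$. Now represent $o_Y$ by a point $(y:0)$. The
subvariety $X\times\{(y:0)\}$ meets $B$ in a Cartier divisor, so its strict
transform $X'\subset V$ is isomorphic to $X$. Moreover $\psi$ contracts $X'$ to
the point $(0:y)$. In the same way, a point $(x:0)\in X$ gives a copy
$Y'\subset V$ of $Y$ which is contracted by $\psi$.

By (\ref{eqkunneth}), $\CH_1(V)$ is spanned by $l$ and by the curves contained in
$X'$ or $Y'$. Hence $\CH_1(W)$ is spanned by $\psi_*l$. This is the class of a
line, so it is nonzero.
\end{proof}

\section{Surfaces}\label{secsurf}

\subsection{Proof of Theorem \ref{theosl2}}

We apply Proposition \ref{propkey} with $X=Y=S$ to the diagonal embedding, so that
$z=L$. The projection formula gives $e_X(L)=e_Y(L)=L\circ\D_S$ and
$Q:=Q(L)={}^t\D_S\circ L\circ\D_S$. Set
$$\lambda=\D_S\circ Q^+\circ{}^t\D_S\in\CH^1(S\times S).$$
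The proposition then reads
\begin{equation}\label{eqL}
L=L_0+L_1,\qquad\text{where }\ L_0=H\times o+o\times H,\quad
L_1=L\circ\lambda\circ L .
\end{equation}
Let $d=\deg H^2$, and define
$$\Lambda_0=\tfrac2d\,(H\times S+S\times H),\qquad\Lambda=\Lambda_0+\lambda .$$

The external products of the classes $S$, $H$ and $o$ span an algebra
$\mathcal{A}$ of correspondences, which acts faithfully on
$\Q\,S\oplus\Q\,H\oplus\Q\,o$. On this space,
$$L_0:\ S\mapsto H,\ \ H\mapsto d\,o,\ \ o\mapsto0,\qquad
\Lambda_0:\ S\mapsto0,\ \ H\mapsto2S,\ \ o\mapsto\tfrac2dH .$$
Put $\pi^0=o\times S$ and $\pi^4=S\times o$. The formulas above show that
$(L_0,\,2\pi^4-2\pi^0,\,\Lambda_0)$ is an $\mathfrak{sl}_2$-triple.

The correspondences $\lambda$ and $L_1$ are symmetric and factor through $\pi_T$,
so they act as zero on $\CH(S)$. Hence their composite with any element of
$\mathcal{A}$, on either side, is zero. Using this and (\ref{eqL}), we get
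$$\lambda L_1\lambda=\lambda L\lambda=\D_S\circ Q^+QQ^+\circ{}^t\D_S=\lambda,
\qquad L_1\lambda L_1=L\lambda L=L_1 .$$
Furthermore $\lambda\circ\lambda\in\CH^0(S\times S)$ and
$L_1\circ L_1\in\CH_0(S\times S)$ belong to $\mathcal{A}$ and act as zero on
$\CH(S)$, so they vanish. It follows that $\pi^1=\lambda L_1$ and
$\pi^3=L_1\lambda$ are orthogonal idempotents, and that
$(L_1,\,\pi^3-\pi^1,\,\lambda)$ satisfies the $\mathfrak{sl}_2$-relations. The two
triples annihilate each other. Their sum is thus the required triple
$(L,\theta,\Lambda)$, with $\pi^2=\Delta_S-\pi^0-\pi^1-\pi^3-\pi^4$.

It remains to check that the $\pi^i$ lift the K\"unneth projectors. In cohomology,
$\lambda$ factors through $H^1(T)$, so it sends $H^3(S)$ to $H^1(S)$ and vanishes
in the other degrees. On $H^1(S)$ we have $L_1=L$, which is an isomorphism onto
$H^3(S)$. The relation $L_1\lambda L_1=L_1$ shows that $\lambda$ is its inverse.
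Hence $\pi^1$ and $\pi^3$ induce the projectors onto $H^1(S)$ and $H^3(S)$, and the
assertion for the other degrees follows. \qed

\subsection{Proof of Theorem \ref{theogamma}}

We view $\Gamma=\Gamma^3(S,o)$ as a correspondence from $S^2$ to $S$. By
(\ref{eqgamma}), its restriction to the generic fiber of the last projection is
$(\eta-o)\times(\eta-o)$. This proves one implication.

Conversely, suppose that this restriction is zero. By the localization sequence,
$\Gamma$ is supported over a proper closed subset of $S$. So there are finitely
many curves $D_i$, morphisms $j_i:D_i\to S$ and cycles
$W_i\in\CH_2(S^2\times D_i)$ such that $\Gamma=\sum_i[j_i]\circ W_i$. Inserting
$\Delta_{D_i}=D_i\times o+o\times D_i+\pi_{D_i}$, we obtain
\begin{equation}\label{eqdec}
\Gamma=w\times o+\sum_iw_i\times j_{i*}D_i+\Gamma',\qquad
\Gamma'=\sum_i[j_i]\circ\pi_{D_i}\circ W_i,
\end{equation}
for some $w\in\CH_2(S^2)$ and $w_i\in\CH_1(S^2)$.

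We first show that $\Gamma=\Gamma'$. Since $\pi_{D_i}$ acts as zero on $\CH(D_i)$,
the correspondence ${}^t\Gamma'$ acts as zero on $\CH(S)$. On the other hand,
(\ref{eqgamma}) gives ${}^t\Gamma_*(S)=0$, and for every divisor $E$ on $S$,
$${}^t\Gamma_*(E)=\Delta_*E-E\times o-o\times E=0$$
by Theorem \ref{theodiag}. Comparing with (\ref{eqdec}), we find that $w=0$ and
that $\sum_i\deg(E\cdot j_{i*}D_i)\,w_i=0$ for all $E$. As the intersection form on
$\CH^1(S)$ is nondegenerate, this forces $\sum_iw_i\times j_{i*}D_i=0$. Thus
$\Gamma=\Gamma'$.

We finish with a weight argument in the manner of \cite{So}. Choose a finite field
$\F_q$ over which $S$, the point $o$, the $D_i$ and the $j_i$ are defined. Let
$\varphi_1,\varphi_2,\varphi_3$ be the commuting operators on $\CH_2(S^3)$ given by
push-forward under the Frobenius endomorphisms of the three factors. Let $P$ be the
product of the characteristic polynomials of Frobenius of the Jacobians $J(D_i)$.
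As in (\ref{eqkill}), we have $P(\varphi_3)\Gamma'=0$. Since $\Gamma'=\Gamma$ is
invariant under permutation of the factors,
$$P(\varphi_1)\Gamma=P(\varphi_2)\Gamma=P(\varphi_3)\Gamma=0 .$$
Moreover $\varphi_1\varphi_2\varphi_3\Gamma=q^2\Gamma$, because $\Gamma$ is a
combination of surfaces defined over $\F_q$. By Weil's theorem, every complex root
of $P$ has absolute value $q^{1/2}$. The four polynomials
$$P(T_1),\quad P(T_2),\quad P(T_3),\quad T_1T_2T_3-q^2$$
therefore have no common complex zero, and they generate the unit ideal of
$\Q[T_1,T_2,T_3]$. Hence $\Gamma=0$. \qed

\end{document}
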